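\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sph}{\mathbb S}
\newcommand{\one}{\mathbf 1}

\title{Sharp Khintchine laws: spheres and golden gates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
How well can a typical point of the sphere $\Sph^d$ be approximated by rational points of the sphere whose denominators involve only finitely many prescribed primes? Work of Ghosh--Gorodnik--Nevo and of Sardari identifies the optimal exponent, but leaves open what happens at that exponent, where Khintchine's theorem predicts an exact criterion. We prove this criterion for every $d\ge2$ and every finite set of odd primes. The approximating function need not be monotone, and the number of solutions obeys an asymptotic formula with square-root error, up to logarithms.

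Our second main result gives the same conclusions for dense orbits of lattices that satisfy the Ramanujan condition. In rank one it holds for every base point, and it applies in particular to Clifford$+T$ circuits. In higher rank we impose a Diophantine condition on the base point and show that it cannot be dropped. Both proofs extend the Chebyshev argument behind Altschuler's theorem that Ramanujan graphs are long-range expanders, from a single radius to all radii at once.
\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $d\ge2$ and a finite nonempty set $S$ of odd primes. Let $\mathcal N_S$ be the set of positive integers with no prime factor outside $S$. Let $\mathcal R_n$ consist of the points of $\Sph^d\cap\Q^{d+1}$ whose coordinates have least common denominator $n$. We use the geodesic distance on $\Sph^d$, and write $\sigma(\varepsilon)$ for the normalized volume of a cap of radius $\varepsilon$.

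\begin{definition}[Approximable points]
Given any function $\psi:\mathcal N_S\to[0,1]$, set
\[
 N_\psi(x,R)=\sum_{n\in\mathcal N_S,\ n\le R}\#\{v\in\mathcal R_n:\dist(x,v)<\psi(n)\},
 \qquad
 \Psi(R)=\sum_{n\in\mathcal N_S,\ n\le R}|\mathcal R_n|\,\sigma(\psi(n)).
\]
A point $x\in\Sph^d$ is \emph{$\psi$-approximable} if $N_\psi(x,R)\to\infty$ as $R\to\infty$.
\end{definition}

The mean of $N_\psi(\cdot,R)$ is $\Psi(R)$, so almost no point is $\psi$-approximable when $\Psi$ is bounded. A \emph{Khintchine law} asserts that almost every point is $\psi$-approximable otherwise. A \emph{Schmidt law}, after \cite{Schmidt}, asserts moreover that $N_\psi(x,R)\sim\Psi(R)$ almost everywhere.

The difficulty is that $\Psi$ may diverge arbitrarily slowly, so a proof can only afford to lose constant factors. The Ramanujan bound, used directly, loses more. On a $(q+1)$-regular Ramanujan graph, it bounds the operator that sums over nonbacktracking paths of length $r$ by $O(rq^{r/2})$ on mean-zero functions. The factor $r$ hides every approximation problem in which the expected number of solutions at step $r$ is below $r^2$.

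Altschuler \cite{Alt} recently showed that the growth of sets suffers no such loss. In a Ramanujan graph, the $r$-neighborhood of any set $E$ has at least $c|E|q^r$ vertices, until it covers most of the graph. His proof applies a Chebyshev polynomial of the first kind to $\one_E$. We use this idea to settle the Khintchine problem in two settings.

\subsection{Rational points on spheres}
The problem of approximating points of a homogeneous variety by its own rational points goes back to Lang \cite{Lang}. When all denominators are allowed, Kleinbock and Merrill \cite{KM} proved the Khintchine law on spheres under a monotonicity assumption, and Kelmer and Yu \cite{KY} counted the solutions. These arguments take place on a quotient of $\mathrm{SO}(d+1,1)$ and do not isolate a set of denominators as sparse as $\mathcal N_S$.

Restricted denominators were studied by Ghosh, Gorodnik and Nevo \cite{GGN13,GGN14}. They found the optimal exponent of approximation on $\Sph^2$ and $\Sph^3$, and proved an analogue of Khintchine's theorem. Even in the best cases, its divergence half requires the series to diverge with $\psi^d$ replaced by $\psi^\alpha$ for some $\alpha>d$. Their Schmidt law on group varieties \cite{GGN22} likewise needs a power to spare. Sardari \cite{Sardari} used theta series to obtain the optimal exponent in higher dimensions. To our knowledge, the exact criterion has remained open, even for $d=2$ and a single prime.

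\begin{theorem}[Main result I: Khintchine and Schmidt laws on spheres]\label{thm:sphere}
Let $\psi:\mathcal N_S\to[0,1]$ be arbitrary. The set of $\psi$-approximable points of $\Sph^d$ is null or conull according as
\begin{equation}\label{eq:series}
 \sum_{n\in\mathcal N_S}n^{d-1}\psi(n)^d
\end{equation}
converges or diverges. In the divergent case $\Psi(R)\to\infty$, and for almost every $x$,
\[
 N_\psi(x,R)=\Psi(R)+O_x\bigl(\Psi(R)^{1/2}(\log\Psi(R))^C\bigr)
 \qquad(R\to\infty),
\]
where $C$ depends only on $d$ and $S$.
\end{theorem}

For example, if $\psi(n)^d=n^{1-d}(\log n)^{-a}$ for large $n$, then almost every point is $\psi$-approximable exactly when $a\le|S|$. The theorem also determines Hausdorff measures, including at the critical dimension.

\begin{corollary}[Jarn\'ik law]\label{cor:jarnik}
Let $0<s<d$ and $\psi(n)\to0$. The set of $\psi$-approximable points has $s$-dimensional Hausdorff measure zero or infinity according as $\sum_{n\in\mathcal N_S}n^{d-1}\psi(n)^s$ converges or diverges.
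\end{corollary}

\subsection{Lattice orbits}\label{sec:orbitsetup}
The same question can be asked about a dense orbit of an $S$-arithmetic group. The first examples are the rotations of Lubotzky, Phillips and Sarnak \cite{LPSsphere}, and the golden gates used to compile quantum circuits \cite{Sarnak,PS}.

Let $M$ be a connected homogeneous Riemannian manifold of dimension $d\ge1$. Let $H$ be a finite product of nontrivial split connected semisimple groups over nonarchimedean local fields, and let $K$ be a product of hyperspecial maximal compact subgroups. The double cosets $K\lambda K$ are indexed by the set $\Lambda^+$ of dominant elements in the cocharacter lattice $\Lambda$. The rank of $\Lambda$ is the rank of $H$. Put $D_\lambda=|K\lambda K/K|$.

Let $\Gamma$ be a group of isometries of $M$, equipped with a homomorphism to $H$ that makes it transitive on $H/K$. Write $\Gamma_\lambda$ for the preimage of $K\lambda K$, and assume that $\Gamma_0$ is discrete and of finite covolume. The spherical Hecke algebra of $H$ then acts on $L^2(\Gamma_0\backslash M)$ through
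\[
 A_\lambda f(x)=\sum_{\gamma\in\Gamma_\lambda/\Gamma_0}f(\gamma^{-1}x).
\]

\begin{definition}[Ramanujan action]
The action is \emph{Ramanujan} if the joint spectrum of the $A_\lambda$ on mean-zero functions is tempered, that is, has unitary Satake parameters.
\end{definition}

For $H=\mathrm{PGL}_2$ over a field with residue field of size $q$, this says that $A_1$ has norm at most $2\sqrt q$ on mean-zero functions.

\begin{definition}[Diophantine base point]
A point $x_0\in M$ is \emph{Diophantine} if there are $c,C>0$ such that
\[
 \#\{\gamma\in\Gamma_\lambda:\dist(\gamma x_0,x_0)<(2D_\lambda)^{-C}\}\le CD_\lambda^{1/2-c}
 \qquad(\lambda\in\Lambda^+).
\]
\end{definition}

For Ramanujan actions the optimal exponent is again due to \cite{GGN13}; see \cite{JK} for optimal exponents under weaker spectral hypotheses. For golden gates, Parzanchevski and Sarnak \cite{PS} show that balls around the circuits of length $t$ cover most of the group once their total volume is much larger than $t^2$. We replace these conditions by the exact one.

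\begin{theorem}[Main result II: Khintchine and Schmidt laws for orbits]\label{thm:orbit}
Suppose that the action is Ramanujan. Let $x_0\in M$ be arbitrary if $H$ has rank one, and Diophantine otherwise. Let $\psi:\Lambda^+\to[0,1]$ be arbitrary, list $\Lambda^+$ in any order as $\lambda_1,\lambda_2,\dots$, and set
\[
 N(x,n)=\sum_{i\le n}\#\{\gamma\in\Gamma_{\lambda_i}:\dist(x,\gamma x_0)<\psi(\lambda_i)\},
 \qquad
 \Psi(n)=\sum_{i\le n}D_{\lambda_i}\frac{\vol B(x_0,\psi(\lambda_i))}{\vol(\Gamma_0\backslash M)}.
\]
If $\Psi$ is bounded, then $N(x,\cdot)$ is bounded for almost every $x\in M$. Otherwise, for almost every $x$,
\[
 N(x,n)=\Psi(n)+O_x\bigl(\Psi(n)^{1/2}(\log\Psi(n))^C\bigr)\qquad(n\to\infty),
\]
with $C$ independent of $\psi$. In rank two, the Khintchine law can fail at a base point that is not Diophantine.
\end{theorem}

\begin{corollary}[Clifford$+T$ circuits]\label{cor:gates}
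Let $\Gamma\subset\mathrm{PU}(2)$ be the Clifford$+T$ group, and let $t(\gamma)$ be the $T$-count of $\gamma$. For almost every $U\in\mathrm{PU}(2)$, the inequality $\dist(U,\gamma)<\psi(t(\gamma))$ has infinitely many solutions if and only if $\sum_t2^t\psi(t)^3=\infty$. In particular, the least $T$-count $t(U,\varepsilon)$ of an $\varepsilon$-approximation to $U$ satisfies, almost surely,
\[
 \liminf_{\varepsilon\to0}\frac{t(U,\varepsilon)-3\log_2(1/\varepsilon)}{\log_2\log(1/\varepsilon)}=-1.
\]
\end{corollary}

\begin{remark}[Scope]
Theorem \ref{thm:sphere} and both corollaries are unconditional. Theorem \ref{thm:orbit} also applies unconditionally to every orbit on $\Sph^2$ of the rotation groups in \cite{LPSsphere}, and to the $\mathrm{PU}(3)$ golden gates of \cite{EP} at split primes. In the latter case every base point is Diophantine, because Liouville's inequality keeps each $\gamma\in\Gamma_\lambda\setminus\{1\}$ at distance at least $(2D_\lambda)^{-C}$ from the identity. For $\mathrm{PSL}_2(\Z[1/p])$ acting on the hyperbolic plane, the Ramanujan hypothesis is still conjectural. We do not treat infinite sets of primes.
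\end{remark}

\section{Counting with Chebyshev kernels}

We deduce both main results from one counting theorem. To explain the method, consider a $(q+1)$-regular graph with adjacency operator $A$ and nonbacktracking operators $A_r$. Let $\mathsf T_r$ be the polynomial with $\mathsf T_r(\cos\theta)=\cos r\theta$. For $r\ge1$,
\begin{equation}\label{eq:model}
 2q^{r/2}\,\mathsf T_r\Bigl(\frac A{2\sqrt q}\Bigr)=A_r-(q-1)(A_{r-2}+A_{r-4}+\cdots).
\end{equation}
This is the kernel used in \cite[Section 2.1]{Alt}. Its total mass is comparable to that of $A_r$, and on a Ramanujan graph its norm on the nontrivial spectrum is at most $2q^{r/2}$.

Two further steps are needed for a Schmidt law. First, each radius $r$ may contribute only $o(1)$ solutions, so the kernels for different radii must be shown to be almost orthogonal. Second, \eqref{eq:model} has negative terms, so we must return from signed counts to true counts. For the second step we expand $A_r$ in Chebyshev kernels. Those of degree close to $r$ are controlled in $L^2$, and the others have little mass.

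\subsection{Ramanujan families}
Let $\Lambda$ be a lattice of rank $k\ge1$ in a Euclidean space. Let $W$ be a finite group of linear isometries of $\Lambda$, and let $\Lambda^+$ be a set of representatives for its orbits. Fix a linear form $\rho$ and a constant $c_0>0$ with $\rho(\lambda)\ge c_0|\lambda|$ on $\Lambda^+$. For $\lambda,\mu\in\Lambda^+$, write
\[
 \mu\preceq\lambda\qquad\text{if}\qquad\rho(\lambda-\mu)\ge c_0|\lambda-\mu|.
\]
The case of \eqref{eq:model} is $\Lambda=\Z$, $W=\{\pm1\}$ and $e^{2\rho(r)}=q^r$.

Let $M$ be a connected homogeneous Riemannian manifold of dimension $d$. Let $X$ be a finite disjoint union of finite-volume quotients $\Gamma_i\backslash M$ by discrete groups of isometries, with its volume normalized to one. We write $\E f$ for the mean of $f$ on $X$, and $f^\circ=f-\E f$. Averaging over balls of radius $\tau$ in $M$ defines a self-adjoint contraction $P_\tau$ of $L^2(X)$ that fixes constants.

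A \emph{configuration} consists of a $\Gamma_i$-invariant multiset in the $i$th copy of $M$, for each $i$, with finitely many orbits and finite multiplicities. Given configurations $(\nu_\lambda)_{\lambda\in\Lambda^+}$ and $0\le\varepsilon\le1$, define functions on $X$ by
\[
 N_{\lambda,\varepsilon}(x)=\#\{v\in\nu_\lambda:\dist(x,v)<\varepsilon\},
 \qquad\varphi_\varepsilon=N_{0,\varepsilon},
\]
where points are counted in the copy of $M$ containing $x$. Below, $c,C>0$ may change from line to line. They never depend on the indices in $\Lambda$ or on the radii.

\begin{definition}[Ramanujan family]\label{def:family}
The configurations $\nu_\lambda$ form a \emph{Ramanujan family} if $\E N_{\lambda,\varepsilon}\asymp e^{2\rho(\lambda)}\varepsilon^d$ and there are functions $F_{\lambda,\varepsilon}$ with the following properties.
\begin{enumerate}
\item[(R1)] For some coefficients with $|a_{\lambda\mu}|\le C(1+|\lambda-\mu|)^C$ and $|b_{\lambda\mu}|\le Ce^{-c|\lambda-\mu|}$,
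\[
 e^{-\rho(\lambda)}N_{\lambda,\varepsilon}=\sum_{\mu\preceq\lambda}a_{\lambda\mu}F_{\mu,\varepsilon},
 \qquad
 F_{\lambda,\varepsilon}=\sum_{\mu\preceq\lambda}b_{\lambda\mu}e^{-\rho(\mu)}N_{\mu,\varepsilon}.
\]
\item[(R2)] There is a unitary representation $\xi\mapsto U^\xi$ of $\Lambda$ on $L^2(X)$, commuting with every $P_\tau$, such that
\[
 F_{\lambda,\varepsilon}^\circ=T_\lambda\varphi_\varepsilon^\circ,
 \qquad\text{where}\quad T_\xi=\frac1{|W|}\sum_{w\in W}U^{w\xi}\quad(\xi\in\Lambda).
\]
\end{enumerate}
The family is \emph{Diophantine} if, in addition,
\begin{equation}\label{eq:dioph}
 N_{\lambda,\varepsilon}(v)\le Ce^{\rho(\lambda)-c|\lambda|}
 \qquad\text{for all }v\in\nu_0\text{ and }\varepsilon\le e^{-C(1+|\lambda|)}.
\end{equation}
\end{definition}

The second identity in (R1) gives
\begin{equation}\label{eq:mass}
 \|F_{\lambda,\varepsilon}\|_1\le Ce^{\rho(\lambda)}\varepsilon^d.
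\end{equation}
Any ball of radius $2$ contains a bounded number of points of $\nu_0$. Hence $\varphi_\varepsilon\le C$ and $\|\varphi_\varepsilon\|_2^2\le C\varepsilon^d$.

\begin{theorem}[Counting theorem]\label{thm:count}
Consider a Ramanujan family that has $k=1$ or is Diophantine. Let $\psi:\Lambda^+\to[0,1]$, list $\Lambda^+$ as $\lambda_1,\lambda_2,\dots$, and set
\[
 N(n)=\sum_{i\le n}N_{\lambda_i,\psi(\lambda_i)},\qquad\Psi(n)=\E N(n).
\]
If $\Psi(n)\to\infty$, then $N(n)-\Psi(n)=O(\Psi(n)^{1/2}(\log\Psi(n))^C)$ as $n\to\infty$, both in $L^1(X)$ and at almost every point. The exponent $C$ does not depend on $\psi$.
\end{theorem}

\subsection{From one radius to many}
The following inequality is the multi-radius form of the bound $|\mathsf T_r|\le1$. Expanding its left side directly would produce kernels indexed by sums $\lambda+\mu$, which are too long to evaluate. The right side involves only differences. In rank one, the proof amounts to adding the squared norm of the corresponding sum of sines.

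\begin{lemma}\label{lem:energy}
For every finite family $f_\lambda\in L^2(X)$,
\[
 \Bigl\|\sum_\lambda T_\lambda f_\lambda\Bigr\|_2^2\le\sum_{\lambda,\mu}\langle T_{\lambda-\mu}f_\lambda,f_\mu\rangle.
\]
\end{lemma}

\begin{proof}
By convexity and unitarity, the left side is at most
\[
 \frac1{|W|}\sum_{w}\Bigl\|\sum_\lambda U^{w\lambda}f_\lambda\Bigr\|_2^2
 =\frac1{|W|}\sum_w\sum_{\lambda,\mu}\langle U^{w(\lambda-\mu)}f_\lambda,f_\mu\rangle.\qedhere
\]
\end{proof}

Short differences can be handled geometrically.

\begin{lemma}\label{lem:short}
For a Diophantine Ramanujan family, there is $B\ge1$ such that
\[
 |\langle T_\xi\varphi_\varepsilon^\circ,\varphi_\delta^\circ\rangle|\le Ce^{-c|\xi|}(\varepsilon\delta)^{d/2}
 \qquad\text{whenever }\xi\in\Lambda\text{ and }\varepsilon,\delta\le e^{-B(1+|\xi|)}.
\]
\end{lemma}

\begin{proof}
As $T_\xi$ depends only on the orbit of $\xi$, we may take $\xi\in\Lambda^+$. By (R2), the inner product equals
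\[
 \langle F_{\xi,\varepsilon},\varphi_\delta\rangle-\E F_{\xi,\varepsilon}\,\E\varphi_\delta.
\]
By \eqref{eq:mass}, the second term is $O(e^{\rho(\xi)}(\varepsilon\delta)^d)$, which is acceptable for large $B$.

If $\mu\preceq\xi$, then $c_0|\mu|\le\rho(\mu)\le\rho(\xi)$, so $|\mu|\le C|\xi|$. For large $B$ we may therefore apply \eqref{eq:dioph} to $\mu$ with radius $\varepsilon+\delta$. Unfolding $\varphi_\delta$ gives
\[
 \langle N_{\mu,\varepsilon},\varphi_\delta\rangle
 \le C\max_{v\in\nu_0}\int_{B(v,\delta)}N_{\mu,\varepsilon}
 \le C\min\{\varepsilon,\delta\}^d\max_{v\in\nu_0}N_{\mu,\varepsilon+\delta}(v)
 \le Ce^{\rho(\mu)-c|\mu|}(\varepsilon\delta)^{d/2}.
\]
Insert this into the second identity of (R1), and use $\sum_\mu e^{-c|\xi-\mu|-c|\mu|}\le Ce^{-c|\xi|/2}$.
\end{proof}

Balls of very different sizes give almost orthogonal functions, with no condition on $\nu_0$.

\begin{lemma}\label{lem:scales}
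For every Ramanujan family, all $\lambda,\mu\in\Lambda^+$ and all $0<\varepsilon\le\delta\le1$,
\[
 |\langle F_{\lambda,\varepsilon}^\circ,F_{\mu,\delta}^\circ\rangle|\le C(\varepsilon\delta)^{d/2}(\varepsilon/\delta)^{1/4}.
\]
\end{lemma}

\begin{proof}
Let $\tau=\sqrt{\varepsilon\delta}$. The contraction $Q=T_\mu^*T_\lambda$ commutes with $P_\tau$, so the inner product is
\[
 \langle Q\varphi_\varepsilon^\circ,\varphi_\delta^\circ\rangle
 =\langle QP_\tau\varphi_\varepsilon^\circ,\varphi_\delta^\circ\rangle
 +\langle Q\varphi_\varepsilon^\circ,\varphi_\delta-P_\tau\varphi_\delta\rangle.
\]
Pointwise, $0\le P_\tau\varphi_\varepsilon\le C(\varepsilon/\tau)^d$, and so $\|P_\tau\varphi_\varepsilon^\circ\|_2^2\le C\varepsilon^d(\varepsilon/\tau)^d$. The bounded function $\varphi_\delta-P_\tau\varphi_\delta$ vanishes at $x$ unless $|\dist(x,v)-\delta|\le\tau$ for some $v\in\nu_0$. Its squared norm is therefore at most $C\delta^d(\tau/\delta)$. Since $\varepsilon/\tau=\tau/\delta=(\varepsilon/\delta)^{1/2}$, Cauchy--Schwarz finishes the proof.
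\end{proof}

We combine these lemmas into the main estimate. Its logarithm involves only the expected number of solutions, and not the size of the indices $\lambda$.

\begin{proposition}[Variance]\label{prop:variance}
Consider a Ramanujan family that has $k=1$ or is Diophantine. Let $I\subset\Lambda^+$ be finite, and let $0<\varepsilon_\lambda\le1$ and $|s_\lambda|\le1$ for $\lambda\in I$. Put $\omega_\lambda=e^{2\rho(\lambda)}\varepsilon_\lambda^d$ and $\omega(J)=\sum_{\lambda\in J}\omega_\lambda$. Then
\[
 \Bigl\|\sum_{\lambda\in I}s_\lambda e^{\rho(\lambda)}F_{\lambda,\varepsilon_\lambda}^\circ\Bigr\|_2^2\le C\,\omega(I)\log^k(2+\omega(I)).
\]
\end{proposition}

\begin{proof}
Call the summands $g_\lambda$. Lemma \ref{lem:scales} says that
\begin{equation}\label{eq:pair}
 |\langle g_\lambda,g_\mu\rangle|\le C\sqrt{\omega_\lambda\omega_\mu}\,\min\{\varepsilon_\lambda/\varepsilon_\mu,\varepsilon_\mu/\varepsilon_\lambda\}^{1/4}.
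\end{equation}

Suppose that $k=1$, and let $I_j=\{\lambda\in I:2^{-j-1}<\varepsilon_\lambda\le2^{-j}\}$. Up to constant factors, the numbers $\sqrt{\omega_\lambda}$ with $\lambda\in I_j$ are distinct terms of a geometric progression of fixed ratio. Their sum is thus at most $C\sqrt{\omega(I_j)}$, and \eqref{eq:pair} gives
\[
 \Bigl\|\sum_{\lambda\in I}g_\lambda\Bigr\|_2^2\le C\sum_{j,l}2^{-|j-l|/4}\sqrt{\omega(I_j)\omega(I_l)}\le C\omega(I).
\]

Now suppose that the family is Diophantine. An index with $\omega_\lambda>e^{\rho(\lambda)}$ satisfies $c_0|\lambda|\le\log\omega(I)$. There are at most $C\log^k(2+\omega(I))$ such indices, and $\|g_\lambda\|_2^2\le C\omega_\lambda$. By Cauchy--Schwarz their sum obeys the required bound, so we discard them.

Put $t_\lambda=1+\log(1/\varepsilon_\lambda)$. Each remaining index has $\rho(\lambda)\le dt_\lambda$, and hence $|\lambda|\le Ct_\lambda$. For $j\ge0$, let $I_j$ now consist of the remaining indices with $2^j\le t_\lambda<2^{j+1}$, and let $G_j=\sum_{\lambda\in I_j}g_\lambda$. The set $I_j$ lies in a ball of radius $C2^j$, so $|I_j|\le C2^{jk}$. We claim that
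\begin{equation}\label{eq:shell}
 \|G_j\|_2^2\le C\omega(I_j).
\end{equation}

If $2^j<2(B+1)$, this holds because $|I_j|$ is bounded. Otherwise, split $I_j$ into a bounded number of blocks $J$ of diameter at most $2^j/(4B)$. For $\lambda,\mu$ in one block we have $\varepsilon_\lambda,\varepsilon_\mu\le e^{1-2^j}\le e^{-B(1+|\lambda-\mu|)}$. Apply Lemma \ref{lem:energy} with $f_\lambda=s_\lambda e^{\rho(\lambda)}\varphi^\circ_{\varepsilon_\lambda}$, and then Lemma \ref{lem:short}:
\[
 \Bigl\|\sum_{\lambda\in J}g_\lambda\Bigr\|_2^2\le C\sum_{\lambda,\mu\in J}e^{-c|\lambda-\mu|}\sqrt{\omega_\lambda\omega_\mu}\le C\omega(J).
\]
Cauchy--Schwarz over the blocks proves \eqref{eq:shell}.

Finally, let $l\ge j+2$. The ratio of a radius from $I_l$ to a radius from $I_j$ is at most $\exp(-2^{l-1})$. By \eqref{eq:pair} and the bounds on $|I_j|$ and $|I_l|$,
\[
 |\langle G_j,G_l\rangle|\le C2^{lk}\exp(-2^{l-3})\sqrt{\omega(I_j)\omega(I_l)}\le C2^{j-l}\sqrt{\omega(I_j)\omega(I_l)}.
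\]
By \eqref{eq:shell}, the last bound also holds for $l\in\{j,j+1\}$. Summing over $j$ and $l$ gives $\|\sum_jG_j\|_2^2\le C\omega(I)$.
\end{proof}

\subsection{From variance to counting}

\begin{proof}[Proof of Theorem \ref{thm:count}]
For $j\ge1$, let $E_j$ be the maximum of $|N(n)-\Psi(n)|$ over all $n\ge0$ with $\Psi(n)\le2^j$. We will show that
\begin{equation}\label{eq:max}
 \E E_j\le Cj^C2^{j/2}.
\end{equation}
This gives the $L^1$ assertion. By Markov's inequality and Borel--Cantelli, it also gives $E_j\le j^{C+2}2^{j/2}$ for all large $j$, almost everywhere, which is the pointwise assertion.

For each integer $0\le t<2^j$, mark the first and last $n$ with $t<\Psi(n)\le t+1$, if there are any. Denote the marked indices by $n_1<\dots<n_h$, where $h\le2^{j+1}$, and put $n_0=0$. Since $N(n)$ is nondecreasing in $n$,
\[
 E_j\le1+\max_{0\le u\le h}|N(n_u)-\Psi(n_u)|.
\]
The first identity in (R1) gives $N(n)-\Psi(n)=\sum_\beta S_\beta(n)$, where $\beta\in\Lambda$ ranges over the points with $\rho(\beta)\ge c_0|\beta|$, and
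\[
 S_\beta(n)=\sum_{i\le n}a_{\lambda_i,\lambda_i-\beta}\,e^{\rho(\lambda_i)}F^\circ_{\lambda_i-\beta,\psi(\lambda_i)}.
\]
Terms with $\lambda_i-\beta\notin\Lambda^+$ or $\psi(\lambda_i)=0$ are omitted. We bound $S_\beta^*=\max_u|S_\beta(n_u)|$ in two ways.

First, the triangle inequality and \eqref{eq:mass} give
\begin{equation}\label{eq:far}
 \|S_\beta^*\|_1\le C(1+|\beta|)^Ce^{-\rho(\beta)}2^j.
\end{equation}

Second, let $n<n'\le n_h$, and apply Proposition \ref{prop:variance} to the indices $\lambda_i-\beta$ with $n<i\le n'$. Their total weight $\omega$ is at most $Ce^{-2\rho(\beta)}(\Psi(n')-\Psi(n))$. The factor $e^{-2\rho(\beta)}$ cancels, because $e^{\rho(\lambda_i)}=e^{\rho(\beta)}e^{\rho(\lambda_i-\beta)}$. We obtain
\[
 \|S_\beta(n')-S_\beta(n)\|_2^2\le C(1+|\beta|)^Cj^k\,(\Psi(n')-\Psi(n)).
\]
Every initial segment of $\{1,\dots,h\}$ is a disjoint union of at most $j+2$ dyadic intervals. There are at most $j+2$ possible lengths, and the increments of $u\mapsto\Psi(n_u)$ over the intervals of one length sum to at most $2^j$. By Cauchy--Schwarz,
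\begin{equation}\label{eq:near}
 \|S_\beta^*\|_2^2\le C(1+|\beta|)^Cj^{k+2}2^j.
\end{equation}

Use \eqref{eq:near} for the $O(j^k)$ points with $c_0|\beta|\le j$. They contribute $O(j^C2^{j/2})$ to $\E E_j$. By \eqref{eq:far}, all other $\beta$ together contribute $O(j^Ce^{-j}2^j)=O(1)$. This proves \eqref{eq:max}.
\end{proof}

\begin{remark}[Related methods]
Before \cite{Alt}, Chebyshev polynomials of the first kind were used to bound diameters in \cite{LPS} and typical distances in \cite{NS}. Nestoridi and Sarnak \cite{NS} also remove the factor $r$ for a single path length on graphs of logarithmic girth, by cutting that length into boundedly many pieces below the girth. The blocks in Proposition \ref{prop:variance} are modeled on that step. The final dyadic decomposition is the Rademacher--Menshov argument, as used in \cite{Schmidt}.
\end{remark}

\section{Spheres}

We now show that the sets $\mathcal R_n$ are part of a Ramanujan family. In every dimension, the points with denominator $p^r$ obey essentially the radial recurrence of a tree with branching number $p^{d-1}$. This is a case of Eichler's commutation relation \cite{Eichler}, and we derive it from Kneser's neighbors \cite{Kneser}.

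\subsection{From neighbors to the tree recurrence}
Put $m=d+1$. Let $\mathcal L$ be the set of lattices $L\subset\Q^m$ that are self-dual for the standard inner product and agree with $\Z^m$ at all primes outside $S$. As the primes in $S$ are odd, these lattices lie in the genus of $\Z^m$. The orbits of $\mathrm O_m(\Z[1/S])$ on $\mathcal L$ are the isometry classes, so there are finitely many. Choose representatives $L_1=\Z^m,L_2,\dots$, with finite stabilizers $\Gamma_i$, and let
\[
 X=\mathrm O_m(\Z[1/S])\backslash(\mathcal L\times\Sph^d)=\bigsqcup_i\Gamma_i\backslash\Sph^d.
\]

Let $L\in\mathcal L$, $v\in\Sph^d\cap\Z[1/S]^m$ and $p\in S$. The \emph{$p$-depth} of $(L,v)$ is the integer $r\ge0$ for which $p^rv$ is primitive in $L_p=L\otimes\Z_p$. Take
\[
 \Lambda=\Z^S,\qquad W=\{\pm1\}^S,\qquad\Lambda^+=\Z_{\ge0}^S,\qquad n_\lambda=\prod_{p\in S}p^{\lambda_p},\qquad e^{2\rho(\lambda)}=n_\lambda^{d-1}.
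\]
Let $\nu_\lambda$ consist of the pairs $(L,v)$ of $p$-depth $\lambda_p$ for every $p\in S$. Over $L_1$, this configuration is exactly $\mathcal R_{n_\lambda}$.

Fix $p\in S$ and put $q=q_p=p^{m-2}$. Two lattices in $\mathcal L$ are \emph{$p$-neighbors} if their intersection has index $p$ in each. Let $A_pf(L,x)$ be the sum of $f(L',x)$ over the $p$-neighbors $L'$ of $L$. These operators are self-adjoint on $L^2(X)$, and they commute with each other and with every $P_\tau$. Let $\one_r(L,v)$ indicate that the $p$-depth equals $r$, and put $Z_r=\one_0+\dots+\one_r$.

\begin{lemma}\label{lem:recurrence}
There are constants $b,s$ with $|s|\le\sqrt q$ such that $Y_p=A_p-b$ acts on constants by $q+1$, and
\begin{equation}\label{eq:recurrence}
 Z_1=(Y_p-s)Z_0,\qquad Z_{r+1}=Y_pZ_r-qZ_{r-1}\quad(r\ge1).
\end{equation}
\end{lemma}

\begin{proof}
The $p$-neighbors of $L$ correspond bijectively to the isotropic lines $\ell$ in $L/pL$. Explicitly, lift $\ell$ to an isotropic vector $e$, and write $L_p=(\Z_pe\oplus\Z_pf)\perp L_0$ with $e,f$ a hyperbolic pair. The corresponding neighbor has $L'_p=(\Z_pp^{-1}e\oplus\Z_ppf)\perp L_0$.

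Suppose that $(L,v)$ has depth $r$. Write $u=p^rv=\alpha e+\beta f+u_0$, so that $2\alpha\beta+u_0\cdot u_0=p^{2r}$, and let $\bar u$ be the image of $u$ in $L/pL$. There are three cases.
\begin{itemize}
\item If $\ell\not\perp\bar u$, then $\beta$ is a unit, and $(L',v)$ has depth $r+1$.
\item If $\ell\perp\bar u$ and $\bar u\notin\ell$, then $p\mid\beta$ and $u_0$ is primitive, so the depth remains $r$.
\item If $\bar u\in\ell$, then $r\ge1$, $\alpha$ is a unit, and $p\mid u_0$. The norm equation forces $p^2\mid\beta$, so the depth becomes $r-1$.
\end{itemize}

A nondegenerate quadratic space of dimension $j$ over $\mathbb F_p$ has
\begin{equation}\label{eq:lines}
 \frac{p^{j-1}-1}{p-1}\quad(j\text{ odd}),\qquad\frac{p^{j-1}-1}{p-1}\pm p^{j/2-1}\quad(j\text{ even})
\end{equation}
isotropic lines, with the sign determined by $j$ and the discriminant. Let $b$ be $p$ times this number for $j=m-2$ and discriminant $-1$. For a nonzero isotropic $\bar u\in L/pL$, that space is $\bar u^\perp/\bar u$. Hence one isotropic line contains $\bar u$, a further $b$ are orthogonal to it, and $q$ are not. In particular, every lattice has $q+1+b$ neighbors.

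If $r=0$, then $\bar u^\perp$ is nondegenerate, of dimension $m-1$ and discriminant $1$. By \eqref{eq:lines} it has $b+1+s$ isotropic lines, where $s=\pm p^{(m-3)/2}$ for odd $m$ and $s=\pm p^{(m-2)/2}$ for even $m$. The sign does not depend on $(L,v)$. These counts give
\[
 Y_p\one_0=\one_1+(1+s)\one_0,\qquad
 Y_p\one_1=\one_2+(q-s)\one_0,\qquad
 Y_p\one_r=\one_{r+1}+q\one_{r-1}\quad(r\ge2).
\]
Summing them proves \eqref{eq:recurrence}.
\end{proof}

\subsection{From theta series to the Ramanujan bound}
Let $\mathcal H_l\subset L^2(X)$ consist of the functions whose restriction to each sphere is a spherical harmonic of degree $l$. It is finite-dimensional and invariant under each $Y_p$. Choose an orthonormal basis of $L^2(X)$ that contains the constant function and consists of real joint eigenfunctions of the $Y_p$, each lying in some $\mathcal H_l$.

We use two classical facts.
\begin{enumerate}
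\item[(i)] Let $f$ be a homogeneous harmonic polynomial of degree $l>0$ and $L\in\mathcal L$. Then $\sum_{u\in L}f(u)e^{2\pi i|u|^2z}$ is a cusp form of weight $m/2+l$ \cite{Shimura}. For $l=0$, the theta series of two lattices in one genus differ by a cusp form of weight $m/2$ \cite{Siegel}.
\item[(ii)] The coefficients of a holomorphic cusp form of weight $\kappa\in\frac12\Z$, $\kappa\ge2$, on a group $\Gamma_0(4N)$ with character, satisfy $a(n^2)=O_\eta(n^{\kappa-1+\eta})$ for every $\eta>0$. For integral weight this is Deligne's theorem \cite{Deligne}. For half-integral weight it is Deligne's theorem applied to the Shimura lift, which is cuspidal when $\kappa\ge5/2$ \cite{Shimura,Cipra}.
\end{enumerate}

\begin{lemma}\label{lem:tempered}
Let $f$ be a nonconstant basis function with $\langle\varphi_\varepsilon,f\rangle\ne0$ for some $\varepsilon$. Then, for each $p\in S$, its $Y_p$-eigenvalue $y$ satisfies $|y|\le2\sqrt{q_p}$.
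\end{lemma}

\begin{proof}
Say $f\in\mathcal H_l$, and extend each $f(L_i,\cdot)$ to a homogeneous harmonic polynomial $f_i$. Pair $f$ with the points of $p$-depth at most $r$ and of depth zero at the other primes:
\[
 z_r=\sum_i\frac1{|\Gamma_i|}\sum_{v\in\Sph^d,\ p^rv\in L_i}f_i(v).
\]
By the Funk--Hecke formula, $\langle\varphi_\varepsilon,f\rangle$ is a multiple of $z_0$, so $z_0\ne0$. By \eqref{eq:recurrence} and the symmetry of the neighbor relation,
\[
 z_1=(y-s)z_0,\qquad z_{r+1}=yz_r-qz_{r-1}\quad(r\ge1).
\]

The number $p^{rl}z_r$ is the coefficient of index $p^{2r}$ in $\sum_i|\Gamma_i|^{-1}\sum_{u\in L_i}f_i(u)e^{2\pi i|u|^2z}$. This is a cusp form by (i); for $l=0$ we use that $f$ is orthogonal to constants. Its weight is at least $2$. Indeed, the genus of $\Z^3$ has one class, so for $m=3$ the space $\mathcal H_0$ contains only constants. Thus (ii) gives $z_r=O_{f,\eta}(q^{r/2}p^{\eta r})$.

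Suppose that $|y|>2\sqrt q$. Then $t^2-yt+q$ has real roots with $|t_1|>\sqrt q>|t_2|$, and the growth bound forces $z_r=z_0t_2^r$. Taking $r=1$ gives $t_2=y-s$, so $s=t_1$. This contradicts $|s|\le\sqrt q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
We verify Definition \ref{def:family} with
\[
 F_{\lambda,\varepsilon}=\prod_{p\in S}\mathsf T_{\lambda_p}\Bigl(\frac{Y_p}{2\sqrt{q_p}}\Bigr)\varphi_\varepsilon.
\]
Fix $p$ and write $x=Y_p/(2\sqrt q)$. By \eqref{eq:recurrence}, we have the identity of formal power series
\[
 \sum_{r\ge0}q^{-r/2}z^r\one_r
 =\frac{(1-z/\sqrt q)(1-sz/\sqrt q)}{1-2xz+z^2}\,\one_0
 =h(z)\Bigl(1+2\sum_{r\ge1}\mathsf T_r(x)z^r\Bigr)\one_0,
\]
where
\[
 h(z)=\frac{(1-z/\sqrt q)(1-sz/\sqrt q)}{1-z^2}.
\]
The Taylor coefficients of $h$ are bounded. Those of $1/h$ decay exponentially, because when $|s|=\sqrt q$ the factor $1-sz/\sqrt q$ cancels against $1-z^2$. Passing to a $p$-neighbor does not change the depth at other primes. We may therefore multiply these identities over $p\in S$ and sum over the points $v$ in a cap, which gives (R1).

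On constants, $Y_p=q+1$. There the polynomial in $Y_p$ that takes $\one_0$ to $\one_r$ has the value $(q-s)q^{r-1}\asymp q^r$ for $r\ge1$. Hence $\E N_{\lambda,\varepsilon}\asymp n_\lambda^{d-1}\varepsilon^d$.

If a basis function has eigenvalues $2\sqrt{q_p}\cos\theta_p$ with all $\theta_p\in[0,\pi]$, let $U^\xi$ multiply it by $\exp(i\sum_p\xi_p\theta_p)$. Let $U^\xi$ fix the other basis functions. Each $P_\tau$ is a scalar on each $\mathcal H_l$, so it commutes with $U^\xi$. Lemma \ref{lem:tempered} gives (R2).

If $(L,v)\in\nu_0$ and $(L,v')\in\nu_\lambda$, then $n_\lambda(v-v')$ lies in the integral lattice $L$. So $v=v'$ or $|v-v'|\ge1/n_\lambda$, which proves \eqref{eq:dioph}.

Now order $\Lambda^+$ by the size of $n_\lambda$. Let $\Psi^*(R)$ be the mean over $X$ of $\sum_{n_\lambda\le R}N_{\lambda,\psi(n_\lambda)}$. It is comparable to the corresponding partial sum of \eqref{eq:series}. On the component $\Gamma_1\backslash\Sph^d$, the function being averaged is $N_\psi(\cdot,R)$. If \eqref{eq:series} converges, monotone convergence shows that $N_\psi(x,\cdot)$ is bounded almost everywhere.

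If \eqref{eq:series} diverges, Theorem \ref{thm:count} gives the stated asymptotic with $\Psi^*$ in place of $\Psi$. Its $L^1$ assertion, integrated over $\Gamma_1\backslash\Sph^d$, gives $\Psi=\Psi^*+O((\Psi^*)^{1/2}(\log\Psi^*)^C)$. We may therefore replace $\Psi^*$ by $\Psi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jarnik}]
The preceding proof shows that $|\mathcal R_n|\le Cn^{d-1}$. In the convergent case, covering by the caps with large $n$ therefore gives measure zero. In the divergent case, Theorem \ref{thm:sphere} shows that almost every point is $\psi^{s/d}$-approximable. The mass transference principle \cite[Theorem 3]{BV} states that if $r_i\to0$ and $\limsup_iB(v_i,r_i^{s/d})$ is conull in $\Sph^d$, then $\limsup_iB(v_i,r_i)$ has infinite $s$-dimensional measure. This gives the claim.
\end{proof}

\section{Lattice orbits}

We return to the setting of Section \ref{sec:orbitsetup}. In higher rank, the Chebyshev kernels become the Hecke operators whose Satake transforms are averages over one Weyl orbit.

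\subsection{From the Satake transform to Chebyshev kernels}
Let $W$ be the Weyl group, and give $\Lambda$ a $W$-invariant Euclidean norm. Define $\rho(\lambda)=\sum_i\langle\lambda^{(i)},\rho_i\rangle\log q_i$. Here $\lambda^{(i)}$ is the component of $\lambda$ in the $i$th factor of $H$, $\rho_i$ is half the sum of the positive roots of that factor, and $q_i$ is the size of its residue field. Choose $c_0$ so that $\rho(\beta)\ge c_0|\beta|$ on the cone spanned by the positive coroots. This cone contains $\Lambda^+$.

We recall the following facts from \cite{Macdonald,Casselman,Gross}. The Satake transform identifies the spherical Hecke algebra with the $W$-invariant trigonometric polynomials on the torus dual to $\Lambda$. It sends the double coset $K\lambda K$ to
\begin{equation}\label{eq:macdonald}
 \widehat A_\lambda(\theta)=\frac{e^{\rho(\lambda)}}{W_\lambda}\sum_{w\in W}\mathbf c(w\theta)e^{i\langle\lambda,w\theta\rangle},
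 \qquad
 \mathbf c(\theta)=\prod_{\alpha>0}\frac{1-q_\alpha^{-1}e^{-i\langle\alpha,\theta\rangle}}{1-e^{-i\langle\alpha,\theta\rangle}}.
\end{equation}
The product is over positive coroots, $q_\alpha$ is the residue size for the factor containing $\alpha$, and $1\le W_\lambda\le|W|$. The $\widehat A_\lambda$ are orthogonal for a constant multiple of the $W$-invariant measure $|\mathbf c(\theta)|^{-2}d\theta$, with squared norms $D_\lambda\asymp e^{2\rho(\lambda)}$. Finally, put
\[
 \widehat T_\lambda(\theta)=\frac1{|W|}\sum_{w\in W}e^{i\langle w\lambda,\theta\rangle}.
\]
The change of basis between the $\widehat A_\lambda$ and the $\widehat T_\lambda$ is triangular for the dominance order. We can thus write
\[
 e^{-\rho(\lambda)}\widehat A_\lambda=\sum_{\mu\preceq\lambda}a_{\lambda\mu}\widehat T_\mu,
 \qquad
 \widehat T_\lambda=\sum_{\mu\preceq\lambda}b_{\lambda\mu}e^{-\rho(\mu)}\widehat A_\mu.
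\]

\begin{lemma}\label{lem:satake}
These coefficients satisfy the bounds in \textup{(R1)}.
\end{lemma}

\begin{proof}
Expand the numerator of $\mathbf c$ in \eqref{eq:macdonald} and apply Weyl's character formula. This writes $e^{-\rho(\lambda)}\widehat A_\lambda$ as a combination of boundedly many irreducible characters of the dual group, with bounded coefficients. Their highest weights $\lambda'$ satisfy $|\lambda'-\lambda|\le C$, because taking the dominant representative is a $1$-Lipschitz map. The multiplicity of $\mu$ in such a character is at most the number of ways to write $\lambda'-\mu$ as an unordered sum of positive coroots. That number is at most $C(1+|\lambda-\mu|)^C$, which bounds $a_{\lambda\mu}$.

Orthogonality, \eqref{eq:macdonald} and $W$-invariance give
\[
 |b_{\lambda\mu}|\le C\Bigl|\int\widehat T_\lambda(\theta)\,e^{-i\langle\mu,\theta\rangle}\,\mathbf c(\theta)^{-1}\,d\theta\Bigr|.
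\]
Since every $q_\alpha>1$, the function $1/\mathbf c$ is real-analytic on the torus, and its Fourier coefficients decay exponentially. Hence $|b_{\lambda\mu}|\le C\sum_we^{-c|w\lambda-\mu|}$. As $\lambda$ and $\mu$ are dominant, $|w\lambda-\mu|\ge|\lambda-\mu|$ for all $w$.
\end{proof}

\begin{proof}[Proof of the counting assertions in Theorem \ref{thm:orbit}]
Let $X=\Gamma_0\backslash M$, and let $\nu_\lambda$ be the multiset $\{\gamma x_0:\gamma\in\Gamma_\lambda\}$. Then $N_{\lambda,\varepsilon}=A_\lambda\varphi_\varepsilon$, and its mean is
\[
 D_\lambda\frac{\vol B(x_0,\varepsilon)}{\vol(\Gamma_0\backslash M)}\asymp e^{2\rho(\lambda)}\varepsilon^d.
\]
The case of bounded $\Psi$ follows by monotone convergence.

Let $F_{\lambda,\varepsilon}$ be the image of $\varphi_\varepsilon$ under the Hecke operator with transform $\widehat T_\lambda$. Lemma \ref{lem:satake} gives (R1). By the Ramanujan hypothesis, each point of the joint spectrum on mean-zero functions is evaluation at some $\theta$ in the torus, unique up to $W$. Make a Borel choice of $\theta$, and use the spectral theorem to define $U^\xi=e^{i\langle\xi,\theta\rangle}$ on mean-zero functions. Let $U^\xi$ fix constants. The Hecke operators commute with $P_\tau$, so $U^\xi$ does too, and (R2) holds.

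Since $\log(2D_\lambda)\asymp1+|\lambda|$, a Diophantine base point satisfies \eqref{eq:dioph}. Theorem \ref{thm:count} now applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gates}]
The Clifford$+T$ group acts transitively on the $3$-regular tree of $\mathrm{PGL}_2(\Q_2(\sqrt2))$. The Clifford group is the stabilizer of a vertex, and $t(\gamma)$ is the distance by which $\gamma$ moves that vertex. The action on $\mathrm{PU}(2)$, with a bi-invariant metric, is Ramanujan. See \cite{Sarnak,PS} for these facts. Theorem \ref{thm:orbit}, with $d=3$ and $D_t\asymp2^t$, gives the criterion.

In particular, for almost every $U$, the inequality $\dist(U,\gamma)^3<2^{-t(\gamma)}t(\gamma)^{-a}$ has infinitely many solutions for $a=1$ and finitely many for each rational $a>1$. Almost every $U$ also lies outside $\Gamma$. Taking logarithms gives the value of the lower limit.
\end{proof}

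\subsection{Failure at exceptional base points}
Let $\Gamma'$ be the Clifford$+T$ group, and let $\Gamma=\Gamma'\times\Gamma'$ act on $M=\mathrm{PU}(2)$ by $(\gamma,\gamma')x=\gamma x\gamma'^{-1}$. Here $H$ is a product of two copies of $\mathrm{PGL}_2(\Q_2(\sqrt2))$. The action is Ramanujan, because each of the two generating Hecke operators has norm at most $2\sqrt2$ on mean-zero functions. Take $x_0=1$ and
\[
 \psi(a,b)^3=2^{-r}(1+r)^{-2},\qquad r=a+b.
\]
There are $r+1$ pairs $(a,b)$ with sum $r$, and each has $D_{(a,b)}\asymp2^r$. So $\Psi$ diverges like the harmonic series.

On the other hand, all the orbit points $\gamma\gamma'^{-1}$ with $a+b=r$ have $T$-count at most $r$, and there are only $O(2^r)$ such points. The balls around them cover a set of volume $O((1+r)^{-2})$. By Borel--Cantelli, almost every $x$ admits only finitely many solutions. Thus the Khintchine law fails at $x_0$, which proves the last assertion of Theorem \ref{thm:orbit}. \qed

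\begin{thebibliography}{99}
\bibitem{Alt} D. J. Altschuler, \emph{Long-range expanders: construction and cutoff}, arXiv:2609.14945 (2026).
\bibitem{BV} V. Beresnevich and S. Velani, \emph{A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures}, Ann. of Math. 164 (2006).
\bibitem{Casselman} W. Casselman, \emph{The unramified principal series of $p$-adic groups I: the spherical function}, Compositio Math. 40 (1980).
\bibitem{Cipra} B. A. Cipra, \emph{On the Niwa--Shintani theta-kernel lifting of modular forms}, Nagoya Math. J. 91 (1983).
\bibitem{Deligne} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974).
\bibitem{Eichler} M. Eichler, \emph{Quadratische Formen und orthogonale Gruppen}, Springer, 1952.
\bibitem{EP} S. Evra and O. Parzanchevski, \emph{Ramanujan complexes and golden gates in $PU(3)$}, Geom. Funct. Anal. 32 (2022).
\bibitem{GGN13} A. Ghosh, A. Gorodnik and A. Nevo, \emph{Diophantine approximation and automorphic spectrum}, Int. Math. Res. Not. (2013).
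\bibitem{GGN14} A. Ghosh, A. Gorodnik and A. Nevo, \emph{Metric Diophantine approximation on homogeneous varieties}, Compositio Math. 150 (2014).
\bibitem{GGN22} A. Ghosh, A. Gorodnik and A. Nevo, \emph{Counting intrinsic Diophantine approximations in simple algebraic groups}, Israel J. Math. 251 (2022).
\bibitem{Gross} B. H. Gross, \emph{On the Satake isomorphism}, in Galois Representations in Arithmetic Algebraic Geometry, Cambridge Univ. Press, 1998.
\bibitem{JK} S. Jana and A. Kamber, \emph{Optimal Diophantine exponents for $\mathrm{SL}(n)$}, Adv. Math. 443 (2024).
\bibitem{KY} D. Kelmer and S. Yu, \emph{Second moment of the light-cone Siegel transform and applications}, Adv. Math. 432 (2023).
\bibitem{KM} D. Kleinbock and K. Merrill, \emph{Rational approximation on spheres}, Israel J. Math. 209 (2015).
\bibitem{Kneser} M. Kneser, \emph{Klassenzahlen definiter quadratischer Formen}, Arch. Math. 8 (1957).
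\bibitem{Lang} S. Lang, \emph{Report on diophantine approximations}, Bull. Soc. Math. France 93 (1965).
\bibitem{LPSsphere} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Hecke operators and distributing points on the sphere I, II}, Comm. Pure Appl. Math. 39 (1986) and 40 (1987).
\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Ramanujan graphs}, Combinatorica 8 (1988).
\bibitem{Macdonald} I. G. Macdonald, \emph{Spherical Functions on a Group of $p$-adic Type}, Ramanujan Institute, Madras, 1971.
\bibitem{NS} E. Nestoridi and P. Sarnak, \emph{Bounded cutoff window for the non-backtracking random walk on Ramanujan graphs}, arXiv:2103.15176 (2021).
\bibitem{PS} O. Parzanchevski and P. Sarnak, \emph{Super-Golden-Gates for $PU(2)$}, Adv. Math. 327 (2018).
\bibitem{Sardari} N. T. Sardari, \emph{The Siegel variance formula for quadratic forms}, preprint (2019).
\bibitem{Sarnak} P. Sarnak, \emph{Letter to Scott Aaronson and Andy Pollington on the Solovay--Kitaev theorem and golden gates} (2015).
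\bibitem{Schmidt} W. M. Schmidt, \emph{A metrical theorem in diophantine approximation}, Canad. J. Math. 12 (1960).
\bibitem{Shimura} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. 97 (1973).
\bibitem{Siegel} C. L. Siegel, \emph{\"Uber die analytische Theorie der quadratischen Formen}, Ann. of Math. 36 (1935).
\end{thebibliography}

\end{document}
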